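\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\GL{\widetilde{GL}{}^+_2(\R)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
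\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newenvironment{pf}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\title{\textbf{Stability conditions and finite groups of symmetries}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} \noindent
Thomas identified a component of the space of stability conditions of the
2-dimensional $A_k$ category with the universal cover of a configuration
space, which is contractible. We prove an equivariant form of this for all
ADE categories and all K3 categories: any group of autoequivalences which is
finite modulo shifts, and preserves the component, has a nonempty and
contractible fixed locus (up to rotation of phases).

This solves the Nielsen realisation problem for the distinguished component
in every Picard rank. It also shows that this component is contractible for
Enriques surfaces, twisted K3 surfaces and the Kuznetsov components of cubic
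and Gushel--Mukai fourfolds. The main step is that the mass of every object
is convex along geodesics, including those that pass through loci where
objects become massless.
\end{abstract}

\maketitle

\section{Introduction}

The main theorem of \cite{Th} says that a component of the space of stability
conditions on the 2-Calabi-Yau category of an $A_k$-chain is the universal
cover of a configuration space, with the braid group as deck group. In
particular it is contractible. This is now known in all ADE types \cite{Br2},
\cite{BT}, \cite{AMY}. The compact analogue is Bridgeland's conjecture
\cite{Br1} on K3 surfaces, proved in Picard rank one in \cite{BB}. For general
K3 categories, Fan, Lee and Li \cite{FLL} have reduced contractibility to a
convexity property of masses, and have announced a proof of that property for
a sequel. Ouchi \cite{Ou} also reports proposed proofs for K3 surfaces.

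We prove a stronger, equivariant, statement. Let $\cD$ be a K3 category with
distinguished component $\Sigma$ (Definition \ref{k3}). Our main result,
Theorem \ref{main}, is that
\begin{quote}
\emph{every finite subgroup of $\Aut(\cD)/[1]$ preserving $\Sigma$ has a
nonempty, contractible fixed locus in $\Sigma/\GL$.}
\end{quote}
Nonemptiness is the categorical Nielsen realisation problem, solved for K3
surfaces of Picard rank one by Fan and Lai \cite{FL}. For the trivial group we
obtain the announced result that $\Sigma$ is the contractible universal cover
of its period domain. For an Enriques involution we obtain contractibility for
Enriques surfaces. Theorem \ref{local} is the corresponding statement for the
categories of \cite{Th} and their ADE analogues, which are the local models.
On the way we prove the convexity of the mass of every object (Theorem
\ref{convex}); no announced result is used.

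\vspace{0.2cm}

\noindent \textbf{Sources.} The idea of studying convexity of mass on a metric
completion is from \cite{FLL}, and the geometry of that completion is due to
Allcock \cite{Al}. Finding fixed points by minimising a convex length function
is Kerckhoff's method \cite{Ke}. Proposition \ref{slope} is a descendant of
Mukai's lemma, and Lemma \ref{tilt} is modelled on an argument of Hara and
Wemyss \cite{HW}. The clocks of Section \ref{finite} are a version of Bessis's
divided Garside categories \cite{Be}, and the complex they form is a variant of
that of \cite{CMW}.


\section{Geometric background}

Our categories are $\C$-linear and dg-enhanced, with Hom complexes $R(E,F)$
and Euler form $\langle\ ,\ \rangle$. Stability conditions $\sigma=(Z,\cP)$
are numerical and have the support property. We write
$\sigma_\psi=\cP(\psi,\psi+1]$, and $E_{>\psi}$, $E_{(\psi,\psi+1]}$ for the
pieces of the Harder-Narasimhan (HN) filtration. Arguments of complex numbers
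are measured in units of $\pi$.

If $E$ has HN factors $E_a$ of phases $\psi_a$, put
\begin{equation} \label{xi}
\xi_E=\sum_ae^{i\pi\psi_a}[E_a]
=\frac{\pi i}2\int_\R e^{i\pi\psi}\,[E_{(\psi,\psi+1]}]\,d\psi .
\end{equation}
For a central charge $U$ write
$U\cdot\xi_E=\sum_a\Re\big(e^{-i\pi\psi_a}U(E_a)\big)$. The \emph{mass} of $E$
is $m_E=Z\cdot\xi_E=\sum_a|Z(E_a)|$. Since $\xi_E$ is continuous in $\sigma$,
the mass is $C^1$, with $dm_E(U)=U\cdot\xi_E$. Along a real analytic path the
HN filtration is piecewise constant, so $m_E$ is convex along any such path on
which every $|Z(v)|$ is convex. This applies to straight lines.

\begin{defn} \label{k3}
A \emph{K3 category} is a triangulated category $\cD$ with finite dimensional
$\Hom^*$ and Serre functor $[2]$, together with a component $\Sigma$ of
$\Stab(\cD)$, such that
\begin{itemize}
\item[(a)] the numerical Grothendieck group $\Lambda$, with the Mukai pairing
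$(\ ,\ )=-\langle\ ,\ \rangle$, is an even lattice of signature $(2,\rho)$,
\item[(b)] the central charge makes $\Sigma$ a covering space of $\cP_0^+$.
\end{itemize}
Here $\cP_0^+$ is a component of the set of vectors in $\Lambda\otimes\C$
whose real and imaginary parts span a positive plane orthogonal to no
\emph{root}, i.e.\ to no $\delta\in\Lambda$ with $(\delta,\delta)=-2$.
\end{defn}

This is Assumption 1.1 of \cite{FLL}. As recalled there, it holds for twisted
K3 surfaces and for the Kuznetsov components of cubic fourfolds and of
Gushel--Mukai fourfolds and sixfolds. Our results are trivial for $\rho=0$, so
we take $\rho\ge1$.

The quotient $\cS=\Sigma/\GL$ covers the complement $\mathbb D^\circ$ of the
root hyperplanes in the symmetric space $\mathbb D$ of positive planes. We
regard $m_E$ as a function on $\cS$ by normalising $Z=(e_1+ie_2,\ \cdot\ )$
with $e_1,e_2$ orthonormal. A unit speed geodesic of $\mathbb D$ has such a
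frame with
\begin{equation} \label{geod}
e_j''=\lambda_j^2e_j,\qquad \lambda_1^2+\lambda_2^2=1,\qquad
\lambda_1\ge\lambda_2\ge0.
\end{equation}

Let $X$ be the metric completion of the universal cover of $\mathbb D^\circ$.
We use the following facts, from \cite{Al} and (\cite{FLL} Lemmas 2.3, 2.6,
2.8 and Propositions 2.9, 2.10). The space $X$ is geodesic. If $x\in X$ lies
over $p\in\mathbb D$, the roots orthogonal to $p$ form an ADE root system. Its
complex Cartan algebra $\mathfrak h$ is an orthogonal summand,
$T_p\mathbb D=T\oplus\mathfrak h$. The exponential map identifies a small ball
about $x$ with a ball about the vertex of the cone
\begin{equation} \label{cone}
T\times\widehat{\mathfrak h},
\end{equation}
where $\widehat{\mathfrak h}$ is the completed universal cover of the
complement $\mathfrak h^{reg}$ of the root hyperplanes. The short geodesics
from $x$ are the radial lines, and the bi-Lipschitz constant tends to 1 as the
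ball shrinks.

It helps to picture type $A_k$, as in \cite{Th}. Objects are then curves among
$k+1$ marked points in the plane, and mass is length. Near $x$ the marked
points form a tiny cluster. A massive object looks like a tangle with strands
running off to infinity, in directions given by its phases. We will formalise
such tangles, and shorten them by surgery until only straight strands remain.


\section{The categories}

Let $\cN$ be generated by an ADE configuration of 2-spherical objects $S_i$;
the diagram may be disconnected or empty. Their Ext algebra $\mathsf E$ is a
zigzag algebra. It is a graded symmetric Frobenius algebra, and is
intrinsically formal \cite{ST}, \cite{EL}, \cite{LW}. So $\cN$ is the category
of dg modules with finite dimensional cohomology over the derived
preprojective algebra $\Pi$. The cohomology of $\Pi$ is finite dimensional in
each degree and vanishes in positive degrees.

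Let $\cW\supset\cN$ be the category of perfect $\Pi$-modules. For $Y\in\cN$
and $M\in\cW$ we have $\Hom^j(Y,M)=\Hom^{2-j}(M,Y)^*$. Define
$[M]\in K(\cN)\otimes\R$ by $\langle[Y],[M]\rangle=\chi(Y,M)$. By Koszul
duality \cite{EL}, \cite{KN}, $R(\bigoplus S_i,\ \cdot\ )$ identifies $\cW$
with the dg $\mathsf E$-modules of finite dimensional cohomology. So when
$\cN$ lies in a K3 category, or in the category $\cW$ of a bigger diagram, the
same formula gives an exact functor
\begin{equation} \label{r}
r\colon\ (\text{ambient category})\longrightarrow\cW .
\end{equation}
It is the identity on $\cN$, and preserves Homs from objects of $\cN$. By
duality it also preserves Homs to them.

The space $\Stab(\cN)$ is the universal cover of $\mathfrak h^{reg}$. Every
heart of a bounded t-structure on $\cN$ is reached from the standard one by
simple tilts, or equivalently by spherical twists \cite{Br2}, \cite{BT},
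\cite{AMY}. The twists extend to the full derived category $D(\Pi)$. So each
heart $A$ comes with a t-structure on $D(\Pi)$, and with a translate $\Pi_A$
of $\Pi$ whose indecomposable summands are dual to the simple objects of $A$.

Order hearts by inclusion of aisles, so that $A\le A[1]$. Intervals are finite
\cite{AMY}, and by \cite{Mi}:
\begin{itemize}
\item[(W)] The hearts between $A$ and $A[1]$ correspond bijectively to the
Weyl chambers. For two of them, $B\le C$ if and only if every $A$-positive
root which is $B$-negative is also $C$-negative.
\end{itemize}
Two simple tilts of $A$ have a join, namely the tilt at the Serre subcategory
generated by both simples. So the hearts form a lattice (\cite{BEZ} Lemma 2.1).

Let $\Gamma M\to M\to LM$ be the localisation triangle for the localising
subcategory of $D(\Pi)$ generated by $\cN$. We have $\Gamma\Pi=\Pi^*[-2]$. So
for $M\in\cW$, the cohomology of $\Gamma M$ is bounded below and finite
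dimensional in each degree. For $M,M'\in\cW$ we get a triangle
$$
R_c(M,M')=R(M,\Gamma M')\ \to\ R(M,M')\ \to\ R_\infty(M,M')=R(M,LM'),
$$
with $H^jR_c(M,M')=H^{2-j}R(M',M)^*$. The last term computes Homs in the
\emph{category at infinity} $\cC=\cW/\cN$. This is the 1-cluster category: it
is 1-Calabi-Yau, it equals $\add\Pi$, and $\End_\cC(\Pi)=H^0\Pi$ \cite{IY}.
Spherical twists act trivially on it. The length
$\len(Y)=\dim\Hom_\cC(\Pi,Y)$ is shift invariant and subadditive.

\begin{lem} \label{heart}
Let $H\in\cW$ satisfy $\Hom^j(H,A)=0=\Hom^j(A,H)$ for $j<0$. Then $H$ is an
iterated extension of two objects of $A$ and one object $Q[1]$, where
$Q\in\add\Pi_A$.
\end{lem}

\begin{pf}
Take cohomology with respect to $A$. Put $H'=\tau_{\le-1}H$, and let $H''$ be
the cone on $H^0(\Gamma H')\to H'$. Then $\Hom^j(H'',A)=0=\Hom^j(A,H'')$ for
$j\le0$. By duality $\Hom^j(H'',A)=0$ for $j\ne1$, so $H''\in\add\Pi_A[1]$.
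\end{pf}

\begin{lem} \label{tilt}
Let $M\in\cW$ satisfy $\Hom^j(M,A)=0$ for $j\notin[0,n]$. Then there is a
heart $B$, obtained from $A$ by at most $n$ tilts, such that either
$M\in\add\Pi_B$, or some $\nu\colon M\to M[k]$ with $k\ge1$ acts nontrivially
on $\Hom^*(M,S)$ for a simple object $S$ of $B$.
\end{lem}

\begin{pf}
Let $n\ge1$. The objects $Y\in A$ with $\Hom(M,Y)=0$ form a torsion-free class
$\mathsf F$, with torsion class $\mathsf T$, say. The tilt
$B=\langle\mathsf F[1],\mathsf T\rangle$ satisfies the same hypothesis as $A$.
If $\Hom^n(M,B)=0$ we use induction. Otherwise $\Hom^n(M,S)\ne0$ for a simple
$S\in B$. This $S$ is not in $\mathsf F[1]$, so it is in $\mathsf T$, and
$\Hom(M,S)\ne0$ too. The summand $P$ of $\Pi_B$ dual to $S$ therefore occurs
at both ends of the minimal resolution of $M$. Take $\nu$ to be the composite
$M\to P[n]\to M[n]$.
\end{pf}

Our tangles are objects of $\cW$ with a filtration at infinity.

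\begin{defn}
An object $F$ of $\cF$ is a module $M\in\cW$ with a finite decreasing
filtration $(M^\psi)_{\psi\in\R}$ in $D(\Pi)$, such that
$M/M^\psi\in L(\cW)$ for all $\psi$, $M^\psi=M$ for $\psi\ll0$, and
$M^\psi=\Gamma M$ for $\psi\gg0$. Morphisms are taken in the filtered derived
category. The jumps $\phi$ are the \emph{phases} of $F$, the graded pieces are
written $\gr_\phi F\in\cC$, and $\len F=\sum_\phi\len\gr_\phi F$.
\end{defn}

Any finite filtration $M_{>\psi}$ of $M$ inside $\cW$ defines such an object,
with $M^\psi$ the fibre of $M\to L(M/M_{>\psi})$. We call the filtration a
\emph{lift} of $F$. Changing $M_{>\psi}$ by an object of $\cN$ does not change
$M^\psi$. Every $F$ has lifts, for instance (\ref{HN}) below.

The category $\cF$ is triangulated, and its shift $[1]$ does not alter phases.
We write $F\{1\}$ for $F[1]$ with all phases increased by 1. The complex
$R_\infty(M,M')$ is filtered by the amount by which maps raise phases. Put
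\begin{equation} \label{Rs}
K^s(F,F')=\text{fibre of }\ R(M,M')\to R_\infty^{<s}(M,M')
=R_\infty/R_\infty^{\ge s}.
\end{equation}
A filtered map is a map $M\to M'$ together with compatible maps of the
quotients $M/M^\psi$. So $K^0$ is the Hom complex of $\cF$, and Hom spaces are
finite dimensional. As $\cF$ is closed under summands in the filtered derived
category, it is Krull-Schmidt.

We call $(P[1],\phi)$ a \emph{strand} if $P$ is an indecomposable summand of
some $\Pi_A$; the notation means that $M=P[1]$ and $\phi$ is the only phase.
The next lemma provides our main surgery.

\begin{lem} \label{split}
There is a $\delta>0$, depending only on $\cN$, with the following property.
If $F\in\cF$ is indecomposable and $\bigoplus_\phi\gr_\phi F$ has at least two
indecomposable summands, then there is a triangle $F\to F'\to F$ with
$\len F'\le2(1-\delta)\len F$.
\end{lem}

\begin{pf}
We claim that the images of
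\begin{equation} \label{ann}
\End(F)\to\bigoplus\End(\gr_\phi F)\quad\text{and}\quad
\Hom^1(F,F)\to\bigoplus\Hom^1(\gr_\phi F,\gr_\phi F)
\end{equation}
are each other's annihilators under the Serre duality of $\cC$.

Represent a lift of $F$ by a filtered dg $\mathsf E$-module $M$ with semifree
graded pieces. Then $R=\Hom_{\mathsf E}(M,M)$ and
$R_c=M\otimes_{\mathsf E}\Hom_{\mathsf E}(M,\mathsf E)$ are filtered. If $t$
is the trace of $\mathsf E$, their duality is
$(f,m\otimes\mu)\mapsto\pm t(\mu f m)$. Under it the natural map $R_c\to R$
becomes the form
$$
(m\otimes\mu,\,m'\otimes\mu')\mapsto\pm\, t\big(\mu'(m)\mu(m')\big),
$$
which is graded symmetric. So the cone $R_\infty=R\oplus R_c[1]$ inherits a
chain level pairing. It is perfect on cohomology and natural in the modules,
so it gives Serre duality on $\cC$. It puts $R$ in duality with $R_\infty/R$,
and $R_\infty^{>0}$ in duality with $R_\infty^{<0}$. Hence $K^0$ is dual, in
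degree 2, to the fibre $K^+$ of $R_\infty^{>0}\to R_\infty/R$. Consider the
triangle $K^+\to K^0\to\gr^0R_\infty$. Its connecting map
$H^1\gr^0R_\infty\to H^2K^+$ is, up to sign, the transpose of
$H^0K^0\to H^0\gr^0R_\infty$. This proves the claim.

Now $\End(F)$ is local. So we can decompose the $\gr_\phi F$ into
indecomposables $Y_1,\dots,Y_n$ in such a way that, modulo the radical of
$\cC$, each endomorphism of $F$ is a scalar plus a strictly triangular matrix.
Let $0\ne\omega_i\in\Hom^1(Y_i,Y_i)$ be dual to the residue map
$\End(Y_i)\to\C$. As $n\ge2$ there are nonzero scalars $c_i$ with sum zero. By
the claim, $\sum c_i\omega_i$ lifts to $\Hom^1(F,F)$. The corresponding
extension has $\len F'\le2\len F-2n$. So we may take $1/\delta$ to be the
greatest length of an indecomposable of $\cC$.
\end{pf}


\section{Stability}

Fix $\sigma=(Z,\cP)\in\Stab(\cN)$ and $F\in\cF$. Let $\tau_{>\psi}$ be the
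truncation onto the aisle of $\sigma_\psi$ in $D(\Pi)$, and put
\begin{equation} \label{HN}
F_{>\psi}=\tau_{>\psi}M^\psi .
\end{equation}
Writing $M\to M/M^\psi$ as a fraction gives an $M'\to M$ in $\cW$ and a
triangle $M'\to M^\psi\to\Gamma(M/M')$. So $F_{>\psi}$ differs from $M'$ by
objects of $\cN$, and lies in $\cW$. The same triangle shows that
$M'=F_{>\psi}$ if and only if
\begin{equation} \label{char}
\Hom\big(M',\cP(\le\!\psi)\big)=0=\Hom\big(\cP(>\!\psi),M/M'\big).
\end{equation}
Thus (\ref{HN}) is a lift of $F$, which we call its HN filtration. A factor
$F_a$ of phase $\psi_a$ has no Homs to $\cP(<\!\psi_a)$ and none from
$\cP(>\!\psi_a)$. Unless $\psi_a$ is a phase of $F$, it lies in $\cP(\psi_a)$.
If $F'_b$ is a factor of another object, then $\Gamma F'_b$ has phases
$\le\psi_b$. So
\begin{equation} \label{van}
\begin{array}{ll}
H^jR_c(F_a,F'_b)=0 & \text{if }\ j+\psi_b-\psi_a<0,\\[1mm]
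H^jR(F_a,F'_b)=0 & \text{if }\ j+\psi_b-\psi_a>2,
\end{array}
\end{equation}
the second line being dual to the first.

Define $\xi_F$ by (\ref{xi}), and the \emph{renormalised mass} by
$$
b_F(\sigma)=Z\cdot\xi_F
=\frac\pi2\int_\R\Im\big(e^{-i\pi\psi}Z(F_{(\psi,\psi+1]})\big)\,d\psi .
$$
It is homogeneous of degree one, and can be negative. Between walls it is a
linear function plus a sum of terms $|Z(F_a)|$. So, like the mass, it is $C^1$
with gradient $\xi_F$, and is convex along straight lines. We write
$|\sigma|=|Z|$ for the norm given by the Euler form.

\begin{defn}
A real valued function $\mu$ on the objects of $\cF$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $\mu(F)\le\mu(F')+\mu(F'')$ for every triangle $F'\to F\to F''$,
with equality for direct sums,
\item[(b)] $\mu(F\{1\})=\mu(F)$,
\item[(c)] $\mu\ge-C\len$ for some constant $C$.
\end{itemize}
\end{defn}

\begin{lem} \label{badm}
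The function $F\mapsto b_F(\sigma)$ is admissible, and
$b_F(\sigma)\ge-C|\sigma|\len F$ with $C$ independent of $\sigma$.
\end{lem}

\begin{pf}
Given a triangle, take the long exact cohomology sequences of the $M^\psi$ and
the $M^{\psi+1}$ with respect to $\sigma_\psi$. They show that
$$
[F'_{(\psi,\psi+1]}]+[F''_{(\psi,\psi+1]}]-[F_{(\psi,\psi+1]}]
$$
is the sum of the classes of the images of two connecting maps. These lie in
$\sigma_\psi$, which gives (a). Condition (b) is clear. Finally apply Lemma
\ref{heart} to the factor $F_a$ and the heart $\sigma_{\psi_a-1/2}$. The
function $\Re(e^{-i\pi\psi_a}Z)$ is nonnegative on this heart, and on $Q[1]$
it is at least $-C|\sigma|\len\gr_{\psi_a}F$.
\end{pf}

\begin{thm} \label{pos}
An admissible function which is nonnegative on all strands is nonnegative on
all of $\cF$.
\end{thm}

\begin{pf}
Suppose that $\mu(F_0)<0$. Throughout we use only objects whose phases lie in
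the set $\Theta$ of integer translates of the phases of $F_0$.

We first perturb $\mu$. Let $\sigma_0$ put the standard heart in a single
phase outside $\Theta+1/2$. By Lemma \ref{heart} the $\sigma_0$-HN filtration
of $F$ refines to one whose factors are shifts of the $S_i$ and of summands of
$\Pi$. For $C$ large, $w(F)=b_F(\sigma_0)+C\len F$ is at least a fixed
positive multiple of the number of simple factors. Next let $S$ run over the
countably many simple objects of hearts. Pick $\epsilon_S>0$ with
$\sum\epsilon_S\dim\Hom^*(\Pi,S)<\infty$, and put
$$
\mu'(F)=\mu(F)+\epsilon\Big(w(F)+\sum_S\epsilon_S\dim\Hom^*(M,S)\Big).
$$
This is finite, admissible, and nonnegative on strands. Fix $\epsilon>0$ so
small that $\mu'(F_0)<0$. By (c) the infimum $-\alpha$ of $\mu'/\len$, over
objects of positive length, is finite and negative. Also
$\mu'\ge-\alpha\len$ on all objects. Choose indecomposables $F_n$ with
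$\mu'(F_n)/\len F_n\to-\alpha$.

If Lemma \ref{split} applies to $F_n$, then
$$
2\mu'(F_n)\ge\mu'(F'_n)\ge-2\alpha(1-\delta)\len F_n,
$$
which is false for large $n$. So we may assume that $F_n=(M_n,\phi_n)$ has one
phase, that $M_n$ is indecomposable both in $\cW$ and in $\cC$, and by (b)
that $\phi_n\in[0,1)$. Then $\len F_n$ is bounded. As $\mu'(F_n)<0$, condition
(c) for $\mu$ bounds $w(F_n)$.

So $M_n$ is built from one shifted summand of $\Pi$ and a bounded number of
shifted simples, arranged in order of their shifts. A large gap in the shifts
would split $M_n$, so they lie in a bounded range. Since $F_n$ is not a
strand, Lemma \ref{tilt} gives $\nu\colon M_n\to M_n[k]$, with $k\ge1$, acting
nontrivially on some $\Hom^*(M_n,S)$. Each heart has finitely many tilts, so
$S$ lies in a finite set independent of $n$.

Because $k\ge1$, the map $\nu$ is a morphism $F_n\to F_n\{k-1\}[1]$ in $\cF$.
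The resulting extension $F'_n$ satisfies
$$
-2\alpha\len F_n\le-\alpha\len F'_n\le\mu'(F_n')
\le2\mu'(F_n)-2\epsilon\epsilon_S .
$$
This is a contradiction for large $n$.
\end{pf}

We need one more admissible function, an intersection number. Let $C$ be a
complex with finite dimensional cohomology groups. A \emph{regularisation} of
$C$ is a sequence of real numbers $\chi_j(C)$ with
$\chi_j-\chi_{j-1}=(-1)^j\dim H^jC$. In a triangle $C'\to C\to C''$,
regularisations of two terms determine one of the third by
\begin{equation} \label{reg}
\chi_j(C)=\chi_j(C')+\chi_j(C'')-(-1)^j\rk\big(H^jC''\to H^{j+1}C'\big).
\end{equation}
This rule is compatible with iterated extensions and $3\times3$ diagrams.
Indeed, on degreewise finite models it says that
$\chi_j+(-1)^j\rk d^j$, a partial Euler sum of the terms, is additive.

Regularise $R(M,M')$ by $\chi_j=\langle[M],[M']\rangle$ for $j\gg0$, and
$R_c(M,M')$ by $\chi_j=0$ for $j\ll0$. These regularise $R_\infty(M,M')$,
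compatibly with triangles in each variable. The result is zero if $M$ or $M'$
is in $\cN$, so it depends only on their images in $\cC$. Hence the complexes
(\ref{Rs}) are regularised, compatibly with triangles in $\cF$. For
$s\notin\Z$ let $k$ be the integer with $0<s+k<1$, and put
$$
\gamma(s)=(-1)^k\chi_k\big(K^s(F,F')\big),\qquad
I(F,F')=\frac\pi2\int_\R\big(\gamma(s)+\gamma(s+1)\big)|\sin\pi s|\,ds .
$$

\begin{lem} \label{int}
The function $I(\,\cdot\,,F')$ is admissible. For any $\sigma$, filter $R$ and
$R_c$ using the HN filtrations of $F$ and $F'$. Let
$\partial\colon H^kR_c^{<s}\to H^{k+1}R^{\ge s}$ be the connecting map, and
$$
e(s)=\dim H^kR_c^{<s}+\dim H^{k+1}R^{\ge s}-\rk\partial\ \ge\ 0 .
$$
Then $e$ has compact support, and
\begin{equation} \label{mukai}
I(F,F')=\pi\int_\R e(s)|\sin\pi s|\,ds\ -\
\Re\langle\xi_F,\overline{\xi_{F'}}\rangle .
\end{equation}
\end{lem}

\begin{pf}
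The support is compact because $R$ is bounded above and $R_c$ is bounded
below. There is a triangle $R^{\ge s}\to K^s\to R_c^{<s}$. By (\ref{van}) its
first term lies in degrees $\le k+1$ and its last in degrees $\ge k$. So
(\ref{reg}) gives
$$
\gamma(s)=e(s)+(-1)^k\sum_{\psi_b-\psi_a\ge s}\langle[F_a],[F'_b]\rangle .
$$
Now $(-1)^k|\sin\pi s|=\sin\pi s$, and
$\frac\pi2\int_{u-1}^u\sin\pi s\,ds=-\cos\pi u$. This proves (\ref{mukai}).

Condition (a) holds for each $\gamma(s)$ by (\ref{reg}). Replacing $F$ by
$F\{1\}$ translates $\gamma$ by 1, which gives (b). For (c), the cone on
$K^{s+1}\to K^s$ is built from the complexes
$R_\infty(\gr_\phi F,\gr_{\phi'}F')$ with $s\le\phi'-\phi<s+1$. Summing over
these, (\ref{reg}) gives
$$
\gamma(s)+\gamma(s+1)\ge
(-1)^k\sum\chi_{k-1}R_\infty(\gr_\phi F,\gr_{\phi'}F').
$$
As $\cC$ has finitely many indecomposables, $I(F,F')\ge-C\len F\len F'$.
\end{pf}


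\section{Deforming the stability condition to a massless wall}

Let $X_\cN=\widehat{\mathfrak h}$ be the completion of $\Stab(\cN)$. It is a
Euclidean cone, and we truncate its angles at $\pi$. Extend $b_F$ to $X_\cN$,
and the pullback of $m_E$ to $X$, by taking $\liminf$. We treat the two cases
together, so let $f$ be either $m_E$ on $X$ or $b_F$ on $X_\cN$.

Let $x$ be a point with central charge $Z_0$, and let $\Delta$ be the set of
roots killed by $Z_0$. Take a small ball about $Z_0$ in the space of central
charges, and remove the hyperplanes of $\Delta$. Let $\cV$ be a component of
the preimage of what remains, chosen to represent the stability conditions
near $x$.

Call a stable object \emph{light} if its class is in $\Delta$, and
\emph{heavy} otherwise. On $\cV$ light objects have small mass, while heavy
ones satisfy a uniform bound $|Z(v)|\ge c\|v\|$ (\cite{FLL} Lemma 2.7; in the
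ADE case there are finitely many classes). By continuity of mass, a light
object has only light factors at nearby points. So the subcategory $\cN'$
generated by the light objects is constant on $\cV$, and each $\sigma\in\cV$
restricts to it. The hearts of the restrictions have finite length, and the
Euler form is positive definite on the span of $\Delta$. Their simple objects
therefore form an ADE configuration.

The root system of $\cN'$ is all of $\Delta$. For if $\delta$ were missing,
the support property would hold uniformly near a general point of
$\delta^\perp$, and our component would extend over that hyperplane. It follows
that the tangent cone at $x$ is $T\times X_{\cN'}$, as in (\ref{cone}). The
radial geodesic $\sigma_t$ with direction $(U,\sigma')\in T\times\Stab(\cN')$
has
$$
Z_t=Z_0+t(U+Z_{\sigma'})+O(t^2),\qquad t^{-1}\sigma_t|_{\cN'}\to\sigma' .
$$
Here $Z_{\sigma'}$ is extended by orthogonal projection onto the span of
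$\Delta$. Primes will indicate that a construction is made for $\cN'$.

\begin{lem} \label{expand}
There are $F'\in\cF'$ and a linear form $\ell$ on $T$ such that, for every
direction $(U,\sigma')\in T\times\Stab(\cN')$, as $t\to0$,
$$
f(\sigma_t)\to f(x)\qquad\text{and}\qquad
\frac d{dt}f(\sigma_t)\to\ell(U)+b_{F'}(\sigma').
$$
\end{lem}

\begin{pf}
We write $E$ for the object in both cases. Consider straight rays $Z_0+tV$
whose directions range over a compact set of regular ones, lifted to $\cV$.
The phases of light objects are constant along them, and those of heavy
objects have bounded derivative. So the slicings stay a bounded distance
apart. We claim that the number and the classes of the factors of $E$ stay
bounded as $t\to0$.

For $b_F$ this holds because only finitely many hearts occur, up to shift. For
$m=m_E$ we have $m'=m_{light}/t+O(m)$, where $m_{light}$ is the mass of the
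light stable factors. So $m'\ge-Cm$, and $m$ is bounded. By convexity $m'$ is
bounded above, so $m_{light}=O(t)$. This proves the claim. It covers the
radial geodesics too, since their points lie on such rays.

Along one fixed ray the HN filtration of $E$ is thus constant for small $t$.
Apply the functor (\ref{r}) for $\cN'$ to it, and label the factors by their
limiting phases. This defines $F'$.

Now join the direction of this ray to any other by a path. Let $\psi$ avoid
the limiting phases of all factors that are not light; there are finitely many
of these. For small $t$, only light factors cross the phase $\psi$ as we move
along the path. So $E_{>\psi}$ changes only by objects of $\cN'$. Hence the
component of $[E_{>\psi}]$ orthogonal to $\Delta$ does not depend on the
direction. And if $\psi$ is not a phase of $\sigma'$, then by (\ref{char})
$rE_{>\psi}$ is the HN truncation $F'_{>\psi}$ for $\sigma'$.

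By (\ref{xi}), $\xi_E(\sigma_t)\to\xi^\perp+\xi_{F'}(\sigma')$, with
$\xi^\perp$ orthogonal to $\Delta$ and independent of the direction. So
$f(\sigma_t)\to f_0=Z_0\cdot\xi^\perp$, and the derivative has the stated
limit with $\ell(U)=U\cdot\xi^\perp$. Finally $f$ is convex along $\sigma_t$;
for $m_E$ this follows from (\ref{geod}). So by Lemma \ref{badm},
$f(\sigma_t)\ge f_0-Ct$ uniformly over all unit directions. Hence $f_0=f(x)$.
\end{pf}

In particular $F\mapsto b_F(x)$ is admissible for every $x\in X_\cN$. Recall
that the \emph{slope} of $f$ at $x$ is
$|\partial f|(x)=\limsup_{y\to x}(f(x)-f(y))_+/d(x,y)$. We will use Ekeland's
principle \cite{Ek}: if $f$ is lower semicontinuous and bounded below on a
complete metric space, then for any $x$ and $\eta>0$ there is a $y$ with
$f(y)\le f(x)-\eta\,d(x,y)$ and $|\partial f|(y)\le\eta$.

\begin{prop} \label{slope}
For every $F\in\cF$ we have $|\partial b_F|^2\ge-I(F,F)$ at every point of
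$X_\cN$.
\end{prop}

\begin{pf}
We use induction on the rank of $\cN$, the case of rank zero being trivial.
First let $x\ne0$, so that $\cN'$ has smaller rank. By Lemma \ref{expand} and
induction,
$$
|\partial b_F|^2(x)\ge|\ell|^2+|\partial b_{F'}|^2(0)\ge|\ell|^2-I(F',F').
$$
Take a ray $\sigma_t$ with direction $(0,\sigma')$. Then
$|\xi_F(\sigma_t)|^2\to|\ell|^2+|\xi_{F'}(\sigma')|^2$. So by (\ref{mukai}) it
is enough to show that $e'(s)\le e(s)$, for generic $s$ and small $t$.

Let $F_a$ be the HN factors for small $t$, with limiting phases $\psi_a$. We
have $R'_c(rF_a,rF_b)=R(F_a,\Gamma'F_b)$ and
$R'(rF_a,rF_b)=R(\Gamma'F_a,F_b)$. The map $\partial'$ is the composite
$$
H^kR_c'^{<s}\to H^kR_c^{<s}\stackrel\partial\longrightarrow
H^{k+1}R^{\ge s}\to H^{k+1}R'^{\ge s}.
$$
If the first arrow is injective and the last is surjective, then
$e'(s)\le e(s)$ by linear algebra.

Let $C_b$ be the cone on $\Gamma'F_b\to\Gamma F_b$, and take a generic
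$\psi>\psi_b$. For small $t$, both $\Gamma'F_b$ and $\Gamma F_b$ have phases
$\le\psi$. The function $\Im(e^{-i\pi(\psi-1)}Z_0)$ is nonnegative on the
heart $\cP_t(\psi-1,\psi]$, and vanishes there exactly on $\cN'$. So $\cN'$
meets this heart in a Serre subcategory. The kernel of
$H^0\Gamma'F_b\to H^0\Gamma F_b$ in this heart therefore lies in $\cN'$. It is
zero, since $\Gamma'F_b\to\Gamma F_b$ is an isomorphism on Homs from $\cN'$.
Hence $C_b$ also has phases $\le\psi$, and
$$
H^jR(F_a,C_b)=0\quad\text{if}\quad j+\psi_b-\psi_a<0 .
$$
For $j=k-1$ and $\psi_b-\psi_a<s$ this gives the injectivity. Dually, the
fibre of $R(F_a,F_b)\to R'(rF_a,rF_b)$ has no $H^j$ when
$j+\psi_b-\psi_a>2$. For $j=k+2$ this gives the surjectivity.

It remains to treat the vertex. Let $c=|\partial b_F|(0)$. If $c>0$, then
$b_F+\frac12|\cdot|^2$ has infimum $-c^2/2$. Ekeland's principle gives a
minimising sequence $x_n$ along which its slope tends to zero. Then
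$|x_n|\to c$ and $|\partial b_F|(x_n)\le c+o(1)$. So $c^2\ge-I(F,F)$ by the
first case.

If $c=0$ then $b_F\ge0$. Let $(P[1],\phi)$ be a strand, with $P$ a summand of
$\Pi_A$. Consider the stability conditions with $\cP(\phi)=A$. They have the
same slicing, and for them the strand is its own HN filtration. Their central
charges approach
$$
Z_P=e^{i\pi\phi}\langle[P],\ \cdot\ \rangle .
$$
So (\ref{mukai}) gives $I\big((P[1],\phi),F\big)\ge Z_P\cdot\xi_F\ge0$. By
Theorem \ref{pos}, $I(F,F)\ge0$.
\end{pf}

\begin{prop} \label{angle}
Let $x,y\in X_\cN$ satisfy $|x|=|y|=\frac12d(x,y)$. Then
$b_F(x)+b_F(y)\ge0$ for every $F\in\cF$.
\end{prop}

\begin{pf}
By Theorem \ref{pos} we may assume that $F=(P[1],\phi)$ is a strand. Put
$c=|[P]|$. When $F$ is its own HN filtration we have $e=0$, because $R(P,P)$
lies in degrees $\le0$ and $R_c(P,P)$ in degrees $\ge2$. So $I(F,F)=-c^2$, and
$|\partial b_F|\ge c$ everywhere.

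Let $P$ be a summand of $\Pi_A$. The stability conditions with
$\sigma_{\phi-1/2}=A$ form a convex cell. Let $p\in X_\cN$ be the point in its
closure with central charge $Z_P/c$. This does not depend on $A$. Indeed the
braid group of $P^\perp\subset\cN$ fixes $P$ and $p$, and is transitive on the
hearts of $P^\perp$. And $A$ is determined by $P$ and $A\cap P^\perp$: its
remaining simple is the only object $S$ with $\Hom^*(P,S)=\C$ in degree 0
whose Homs to and from $A\cap P^\perp$ lie in degree 1.

We claim that $b_F\ge-c$ on the unit sphere, and that unit vectors with
$b_F\to-c$ converge to $p$. It suffices to consider $\sigma\in\Stab(\cN)$. Put
$B=\sigma_{\phi-1/2}$ and $\theta=\Re(e^{-i\pi\phi}Z)$. By Lemma \ref{heart},
$P[1]$ is an iterated extension of some $Q[1]$ and of shifts of simples $Y_j$
of $B$, and
$$
b_F(\sigma)\ge-\theta(Q)+\sum\theta(Y_j).
$$
Since $Q\cong P$ in $\cC$, $Q$ is a braid translate of $P$, and $|[Q]|=c$. So
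$b_F(\sigma)\ge-c$. If we are close to equality then $Z$ is close to $Z_Q/c$
and every $\theta(Y_j)$ is small. So no $Y_j$ is the simple dual to $Q$. The
$Y_j$ are then orthogonal to $Q$ on both sides, and $P\cong Q$ since $P$ is
indecomposable. Thus $p$ lies in the closure of the cell of $B$, and $\sigma$
is close to $p$. This proves the claim.

Now apply Ekeland's principle on the closed ball of radius $n$ about $x$, with
$\eta=c-n^{-2}$. The resulting point $x_n$ cannot be interior. So
$d(x,x_n)=n$ and
$$
-c|x_n|\le b_F(x_n)\le b_F(x)-cn+1/n .
$$
By the claim $x_n/|x_n|\to p$. Therefore
$|x_n|-n\to|x|\cos\angle(x,p)$, and
$$
b_F(x)\ge-c|x|\cos\angle(x,p).
$$
The same holds for $y$. Since $\angle(x,p)+\angle(p,y)\ge\pi$, the two cosines
have sum at most zero.
\end{pf}

A \emph{current} on a K3 category is a finite formal sum
$\mathbf E=\sum w_iE_i$ of objects up to shift, with real weights $w_i\ge0$.
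Put $m_{\mathbf E}=\sum w_im_{E_i}$ and
$$
\kappa(\mathbf E)=\inf_{(e,e)=1}\ \sum w_i\big|(e,[E_i])\big| .
$$
We say that $\mathbf E$ \emph{fills} if the classes with $w_i>0$ span
$\Lambda\otimes\R$. In that case $\kappa(\mathbf E)>0$.

\begin{thm} \label{convex}
In a K3 category, the mass of every object is convex along every geodesic of
$X$. Moreover $m_{\mathbf E}^2-\frac12\kappa(\mathbf E)^2t^2$ is convex along
every unit speed geodesic, for every current $\mathbf E$.
\end{thm}

\begin{pf}
Write $m=m_{\mathbf E}$ and $\kappa=\kappa(\mathbf E)$. Over $\mathbb D^\circ$,
(\ref{geod}) gives $|Z(v)|''\ge(e_1,v)^2/2|Z(v)|$. Summing over HN factors and
using Cauchy-Schwarz, $m''\ge\kappa^2/2m$. So $(m^2)''\ge\kappa^2$.

Let $x\in X$, and let $\ell,b$ be the weighted sums of the functions in Lemma
\ref{expand}. For a unit direction $(U,y)$ and small $t$ we get
\begin{eqnarray*}
m(\sigma_t) &\ge& m(x)+t\big(\ell(U)+b(y)\big),\\
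m(\sigma_t)^2 &\ge& m(x)^2+2t\,m(x)\big(\ell(U)+b(y)\big)+\kappa^2t^2/2,\\
m(\sigma_{st}) &\le& (1-s)m(x)+s\,m(\sigma_t)\qquad(0\le s\le1).
\end{eqnarray*}
These hold at first for $y\in\Stab(\cN')$. They follow for all
$y\in X_{\cN'}$ on approximating $\sigma_t$ by points that realise the
$\liminf$. The last inequality, with lower semicontinuity, shows that $m$ is
continuous along geodesics.

If $x$ is an interior point of a geodesic, its two directions $(U_\pm,y_\pm)$
are at distance 2 in the cone (\ref{cone}). This forces $U_-=-U_+$ and
$|y_+|=|y_-|=\frac12d(y_+,y_-)$. By Proposition \ref{angle} the two first
order terms have nonnegative sum. So both functions in the statement satisfy
the midpoint inequality on all small intervals centred at any point. A
continuous function with this property is convex.
\end{pf}


\section{Finite groups of symmetries} \label{finite}

We begin with the ADE categories. A pair $(\Phi,\lambda)\in\Aut(\cN)\times\R$
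acts on $\Stab(\cN)$ by applying $\Phi$ and then adding $\lambda$ to all
phases. So it fixes $\sigma$ when
$$
\Phi\cP(\phi)=\cP(\phi+\lambda)\qquad\text{and}\qquad
Z\circ\Phi=e^{i\pi\lambda}Z .
$$
The pair $([1],1)$ acts trivially. For cyclic groups the next result is
closely related to the Springer theory of braid groups in \cite{Be}.

\begin{thm} \label{local}
Let $\widetilde G\subset\Aut(\cN)\times\R$ be a subgroup containing the group
generated by $([1],1)$ with finite index. Then its fixed locus in $\Stab(\cN)$
is nonempty and contractible.
\end{thm}

\begin{pf}
Choose $h=1/n$, with $n\ge3$, such that every $\lambda$ lies in $h\Z$. A
\emph{clock} is an increasing sequence of hearts $A=(A_j)_{j\in h\Z}$ with
$\Phi A_j=A_{j+\lambda}$ for all $(\Phi,\lambda)\in\widetilde G$. Clocks
exist: fix any heart $H$, and let $A_j$ be the join of the $\Phi H$ with
$j-1<\lambda\le j$. They form a lattice, with an automorphism
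$(sA)_j=A_{j+h}$. A fixed stability condition $\sigma$ has a clock
$c(\sigma)=(\sigma_j)$.

Let $K$ be the simplicial complex whose vertices are the clocks, and whose
simplices are the finite sets in which $B\le sB'$ for all $B,B'$. Equivalently
they lie in some interval $[A,sA]$. On the full subcomplex spanned by
$[A,s^kA]$, the map $B\mapsto B\wedge s^{k-1}A$ is simplicial and contiguous
to the identity. So these subcomplexes are contractible. Every finite
subcomplex lies in one, so $K$ is contractible. We will factor the identity of
the fixed locus through $K$, up to homotopy.

By (W), a root $\delta$ is $A_j$-positive for exactly $n$ consecutive values
of $j$ modulo 2. Let $j_A(\delta)$ be the last of them, and put
$$
\Omega_A=\big\{Z:\ \Re\big(e^{-i\pi j_A(\delta)}Z(\delta)\big)>0
\text{ for all roots }\delta\big\}.
$$
This is a convex subset of $\mathfrak h^{reg}$. By (W), each $Z\in\Omega_A$
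has a unique lift $\sigma$ with $A_0\le\sigma_{1/2}\le A_1$. We claim that
\begin{equation} \label{sandwich}
A_{j+h}\le\sigma_{j+1/2}\le A_{j+1}\qquad\text{for all }j .
\end{equation}

Suppose that $A_j\le\sigma_{j+1/2}\le A_{j+1}$. A root which is
$A_j$-positive and $A_{j+h}$-negative has argument in $(j-\frac12,j+\frac12)$.
So it is $\sigma_{j+1/2}$-negative, and (W) gives $A_{j+h}\le\sigma_{j+1/2}$.
Both $\sigma_{j+h+1/2}$ and $A_{j+h+1}$ now lie between $\sigma_{j+1/2}$ and
its shift. A root with argument in $(j+\frac12,j+h+\frac12]$ has
$j+h\le j_A(\delta)\le j+1$, so it is $A_{j+h+1}$-negative. By (W) again,
$\sigma_{j+h+1/2}\le A_{j+h+1}$. Induction and periodicity prove
(\ref{sandwich}).

Since $A_0\le\sigma_{1/2-h}$ and $\sigma_{1/2}\le A_1$, the condition defining
the lift persists near $\sigma$. So the lift is continuous on $\Omega_A$. By
(\ref{sandwich}) it takes invariant central charges to fixed stability
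conditions.

For a heart $H$ let $\rho_H$ be the linear form equal to 1 on its simples. To
a clock $B$ assign the invariant central charge
$$
Z_B=\sum_{j\in h\Z/\Z}ie^{i\pi j}\rho_{B_j}.
$$
Then $Z_B(\delta)$ is a positive combination of the $n$ unit vectors with
arguments $j_B(\delta)-\frac12+h,\dots,j_B(\delta)+\frac12$. If
$A\le B\le sA$ then $j_B(\delta)$ is $j_A(\delta)$ or $j_A(\delta)-h$, so
$Z_B\in\Omega_A$. Its lift satisfies
$B_0\le A_h\le\sigma_{1/2}\le A_1\le B_1$, so does not depend on $A$.
Extending linearly over simplices gives a map $g$ from $K$ to the fixed locus,
which is therefore nonempty.

The interiors of the sets $\{\sigma:B\le c(\sigma)\le sB\}$ cover the fixed
locus; take $B_j=\sigma_{j-h/2}$. A subordinate partition of unity defines a
map $f$ from the fixed locus to $K$. Let $A$ be the meet of the vertices of
the simplex containing $f(\sigma)$. These vertices, and $c(\sigma)$, all lie
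in $[A,sA]$. So $Z_\sigma(\delta)$ has argument within $h$ of $j_A(\delta)$,
and $Z_\sigma\in\Omega_A$. Its lift is $\sigma$, because
$A_0\le\sigma_{1/2}\le\sigma_{1-h}\le A_1$. The straight segment in $\Omega_A$
thus lifts to a path of fixed points from $\sigma$ to $gf(\sigma)$. So $gf$ is
homotopic to the identity.
\end{pf}

We can now put the local and global pictures together.

\begin{thm} \label{main}
Let $(\cD,\Sigma)$ be a K3 category. Then $\Sigma$ is contractible, and so is
the universal cover of $\cP_0^+$. For every finite subgroup
$G\subset\Aut(\cD)/[1]$ preserving $\Sigma$, the fixed locus of $G$ in
$\cS=\Sigma/\GL$ is nonempty and contractible.
\end{thm}

\begin{pf}
Let $\mathbf E$ be a filling current. Since $X$ is geodesic, Theorem
\ref{convex} makes every minimising sequence for $m_{\mathbf E}$ Cauchy. So
$m_{\mathbf E}$ has a unique minimum $\beta(\mathbf E)\in X$. This depends
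continuously on the weights. For if $\mathbf E'\to\mathbf E$, using a fixed
finite set of objects, then $m_{\mathbf E'}\ge(1-o(1))m_{\mathbf E}$
everywhere, while $m_{\mathbf E'}\to m_{\mathbf E}$ at $\beta(\mathbf E)$. So
the points $\beta(\mathbf E')$ are minimising for $m_{\mathbf E}$.

Next we show that at any $\sigma\in\cS$ the differentials $dm_E$ positively
span the cotangent space. Otherwise there is a tangent vector $U\ne0$ with
$dm_E(U)\ge0$ for all $E$. We regard $U$ as a central charge vanishing on the
positive plane of $\sigma$. By convexity no mass decreases along the ray
$Z+tU$, so the support property holds on it with a uniform constant. The whole
ray therefore lifts to $\Sigma$. But for large $t$ it leaves $\cP_0^+$, a
contradiction.

So near each $\sigma$ we can choose a filling current $\mathbf E_\sigma$,
depending continuously on $\sigma$, whose mass is critical at $\sigma$. These
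conditions are convex, so a partition of unity gives such a choice on all of
$\cS$. By Theorem \ref{convex}, every lift of $\sigma$ to $X$ is the minimum
$\beta(\mathbf E_\sigma)$. There is thus only one lift. So $\cS$ is the
universal cover of $\mathbb D^\circ$, and $G$ acts on its completion $X$.

Let $\mathbf E_0$ be a $G$-invariant filling current. Then
$\beta(\mathbf E_0)\in X^G$, so $X^G$ is nonempty. For $\sigma\in\cS^G$ we may
average $\mathbf E_\sigma$ over $G$. Then
$$
(\sigma,t)\mapsto\beta\big((1-t)\mathbf E_\sigma+t\mathbf E_0\big)
$$
is a null-homotopy of the inclusion $\cS^G\subset X^G$. It remains to see that
this inclusion is a weak equivalence.

Let $x\in X^G$, with massless category $\cN'$. Lift the points of $\cS$ near
$x$ to $\Sigma$, using the orthonormal frames transported from $x$ along
radial geodesics. An autoequivalence $\Phi$ representing an element of $G$
preserves this lift up to a rotation of phases $\lambda(\Phi)$. This rotation
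is constant modulo 2, and so constant. Hence $\Phi$ preserves $\cN'$. The
identification of a ball about $x$ with a ball in $T\times X_{\cN'}$ is then
equivariant, where $G$ acts linearly on $T$, and on $\Stab(\cN')$ by the pairs
$(\Phi|_{\cN'},\lambda(\Phi))$.

So a small ball about $x$ in $X^G$ is a cone. It meets $\cS^G$ in the part of
$T^G\times\Stab(\cN')^G$ of small norm. By rescaling and Theorem \ref{local}
this part is nonempty and contractible. Such balls form a basis for the
topology of $X^G$, and a map which is a weak equivalence over each member of a
basis is a weak equivalence (\cite{Mc} Theorem 6). So the manifold $\cS^G$ is
nonempty and contractible. Taking $G$ trivial, $\cS$ is contractible, and so
is the principal $\GL$-bundle $\Sigma$ over it.
\end{pf}

\begin{cor}
Let $(\cD,\Sigma)$ be a K3 category.
\begin{itemize}
\item[(a)] If $\Phi$ preserves $\Sigma$ and $\Phi^n\cong[k]$ with $n\ge1$,
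then some $\sigma\in\Sigma$ is of Gepner type: $\Phi\cP(\phi)=\cP(\phi+k/n)$
for all $\phi$, and $Z\circ\Phi=e^{i\pi k/n}Z$.
\item[(b)] If a finite subgroup $G\subset\Aut(\cD)$ preserves $\Sigma$, then
$\Sigma^G$ is nonempty and contractible.
\item[(c)] The distinguished component of the space of stability conditions of
any complex Enriques surface is contractible.
\end{itemize}
\end{cor}

\begin{pf}
A group fixing a point of $\cS$ acts on a normalised stability condition above
it by rotations, given by a homomorphism $\lambda$ to $\R$ with
$\lambda([1])=1$. This proves (a). In (b) $\lambda$ vanishes, so $\Sigma^G$ is
the whole preimage of $\cS^G$. By \cite{MMS}, the component in (c) is
identified with a component of $\Sigma^\iota$, where $\iota$ is the covering
involution of the K3 double cover. So (c) follows from (b).
\end{pf}

Huybrechts \cite{Hu} showed that a group of symplectic autoequivalences of a
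K3 surface which fixes a point of $\Sigma$ embeds in the Conway group $Co_0$,
fixing a sublattice of the Leech lattice of rank at least four. By (b) this
applies to every finite group of symplectic autoequivalences preserving
$\Sigma$.

Finally, Theorem \ref{main}, like the theorem of \cite{Th}, concerns one
component. We have not shown that $\Stab(\cD)$ has no others, and this is why
$G$ is assumed to preserve $\Sigma$. For twisted K3 surfaces the
autoequivalences permute the components transitively \cite{Ou}, so there the
theorem applies to each of them.

\end{document}
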